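\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\uu}{{\mathbf u}}
\newcommand{\vv}{{\mathbf v}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}

\title[Spherical codes beyond Rankin's bound]
{Optimal spherical codes\\ just beyond Rankin's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal spherical code with $2n+1$ points in $\R^n$ for all
sufficiently large $n$, and the optimal angle for $2n+2$ points for infinitely
many $n$. For $2n+k$ points with $1\le k\le n$ we find the order of magnitude
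of the optimal cosine, which disproves a conjecture of Balla. The proofs start
from an extension of the row inequalities of Pfender and Balla.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\noindent
An \emph{$(n,N,\alpha)$-code} consists of $N$ unit vectors in $\R^n$ whose
pairwise scalar products are at most $z=\cos\alpha$. For $n\ge2$ let
$\rho(n,N)$ be the least $z$ for which such a code exists. In 1955
Rankin~\cite{R} found $\rho(n,N)$ for $N\le2n$ and showed that it is positive
for $N>2n$. This paper is about the range $N=2n+k$ which comes next.

The linear programming method of Delsarte, Goethals and Seidel~\cite{DGS} is
weak in this range. Pfender~\cite{P} added to it an inequality for a single row
of the Gram matrix, and the largest gains in his table of angles occur at
$N=2n+1$ and $N=2n+2$. Semidefinite programming later gave better bounds in
fixed dimensions and settled some cases, among them
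$\rho(4,10)=\frac16$ \cite{BV,CLL}. For large $n$, Bukh and Cox~\cite{BC}
constructed codes with $z=O(\sqrt k/n)$. The best lower bound we know of is due
to Balla~\cite{B}:
\begin{equation}\label{balla}
\rho(n,2n+k)\ \ge\ \frac{(\frac8{27}k+1)^{1/3}-1}{2n+k}.
\end{equation}
He conjectured that $n\,\rho(n,2n+k)$ has order $k^{1/3}$ when $n$ is large
compared with~$k$.

Here we replace these bounds by sharp ones. They are listed in
Table~\ref{tab}, where $s_n$ denotes the root $s>n$ of
\begin{equation}\label{cubic}
(s+n)(s-n)^2=4n(n-1).
\end{equation}

\begin{table}[h]
\[
\begin{array}{|c|c|l|}
\hline
k&\text{bound \eqref{balla}}&\text{new result}\\
\hline
1&\approx0.045/n&\rho=1/s_n,\text{ the code is unique}\\
2&\approx0.084/n&\rho\ge1/(n+2),\text{ sharp for infinitely many }n\\
1\ll k\ll n^{1/2}&\Omega(k^{1/3}/n)&\rho=(1+o(1))\sqrt{k/2}\,/\,n\\
n^{1/2}\le k\le n^{3/4}&\Omega(k^{1/3}/n)&\rho=\Theta(n^{-3/4})\\
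n^{3/4}\le k\le n&\Omega(k^{1/3}/n)&\rho=\Theta(k^{1/3}/n)\\
\hline
\end{array}
\]
\caption{The value of $\rho=\rho(n,2n+k)$ for large $n$}\label{tab}
\end{table}

Take a code with $0\le z<1$, scale its vectors by $(1-z)^{-1/2}$, and put
$\eps=z/(1-z)$. The Gram matrix becomes $G=I-A+\eps J$, where $J$ is the
all-ones matrix, and
\begin{itemize}
\item $A$ is symmetric, non-negative and \emph{hollow} (its diagonal is zero),
\item $G$ is positive semidefinite of rank at most $n$.
\end{itemize}
Conversely, every such matrix comes from a code. We will project codes to
subspaces, and for this we need a slightly larger class of matrices.

\begin{definition}
A \emph{system} is a pair $(A,h)$, where $A\in\R^{N\times N}$ is symmetric,
non-negative and hollow, $h\in\R^N$ is non-negative, and $G=I-A+hh^\top$ is
positive semidefinite. Its \emph{excess}, \emph{weight} and \emph{mesh} are
\[
k=N-2\rk G,\qquad w=|h|^2,\qquad \delta=\max_ih_i^2 .
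\]
We write $\lambda=1+w$.
\end{definition}

A code gives a system with $h=\sqrt\eps\,\one$. Its excess is at least $N-2n$,
its weight is $N\eps$ and its mesh is $\eps$.

In Section~\ref{classic} we recall the known row inequalities and two facts on
non-negative matrices.

In Section~\ref{extension} we add paths of length two to the row inequality. It
then forces most points of a good code into nearly antipodal pairs, and this
gives a lower bound on the weight of a system.

In Section~\ref{result} we prove the main result, $\rho(n,2n+1)=1/s_n$ for
large $n$. Section~\ref{petersen} treats $2n+2$ points, and
Section~\ref{range} treats $2n+k$ points. The codes needed there are built in
the appendix. The two exact results are proved only for sufficiently large $n$,
and we have not computed the thresholds.

\subsection*{Notation}
We write $|x|$ for the Euclidean norm, $\|X\|$ for the operator norm, $\|X\|_F$
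for the Frobenius norm, and $\|X\|_1=\sum_{i,j}|X_{ij}|$. Row $i$ of $X$, read
as a vector, is $X_i$. The submatrix with rows $P$ and columns $S$ is $X_{PS}$,
and $X_S=X_{SS}$. Inequalities $\le$ between matrices or vectors are entrywise,
while $\preceq$ is the semidefinite order. Finally $t_+=\max\{t,0\}$.

\section{The classical approach}\label{classic}

Fix a point $x_0$ of a code, and let $t_i=\langle x_0,x_i\rangle$ for the other
points $x_i$. The main theorem of~\cite{P} says that for $0\le z<1$,
\[
\sum_{t_i<-\sqrt z}(t_i^2-z)\le1-z .
\]
Suppose that this sum has $r$ terms, and put $S=\sum t_i^2$ and
$y=\sum|t_i|x_i$ over these terms. Then
$S^2=\langle x_0,y\rangle^2\le|y|^2\le(1-z)S+zrS$, which proves the inequality.
Balla~\cite{B} tests the Gram matrix against a similar non-negative vector and
obtains
\[
\sum_{t_i<0}t_i^2\le1+z\Big(\sum_{t_i<0}t_i\Big)^2 .
\]
He derives \eqref{balla} by summing over $x_0$ and comparing with the rank.

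We will use non-negativity in two more standard ways.

\begin{lemma}\label{norm}
Let $(A,h)$ be a system and let $T$ be diagonal with entries in $[0,1]$. Then
$\|TAT\|\le1+|Th|^2$. In particular $\|A\|\le\lambda$, and
$\|A_S\|\le1+|S|\delta$ for every set $S$ of indices. If $|S|\delta\le1$, then
the matrix $A_{*S}$ formed by the columns in $S$ has norm at most
$3\sqrt\lambda$.
\end{lemma}

\begin{proof}
We have $TAT\preceq T^2+(Th)(Th)^\top$, and the norm of a symmetric
non-negative matrix is its largest eigenvalue. For the last claim let
$T_{ii}=1$ on $S$ and $T_{ii}=\lambda^{-1/2}$ elsewhere. Then $|Th|^2\le2$ and
$A_{*S}=T^{-1}(TAT)_{*S}$.
\end{proof}

\begin{lemma}[see \cite{BHKW}]\label{half}
If $B$ is symmetric, non-negative and hollow, then some set $S$ containing at
least half of the indices satisfies $\|B_S\|\le\frac12\|B\|$.
\end{lemma}

\begin{proof}
The Perron vectors of the connected components give a positive vector $y$ with
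$By\le\|B\|y$. Split the indices into two parts so that the sum of
$B_{ij}y_iy_j$ over pairs in the same part is minimal. Moving one index does not
decrease this sum, so both parts $S$ satisfy $B_Sy_S\le\frac12\|B\|y_S$.
\end{proof}

It follows that
\begin{equation}\label{wone}
\text{every system with $k\ge1$ has $w\ge1$.}
\end{equation}
Indeed, if $w<1$, the two lemmas give a set $S$ with $|S|\ge N/2>\rk G$ and
$\|A_S\|<1$. Then $G_S$ is positive definite, which is impossible. In particular
$\rho(n,2n+1)\ge1/(2n+2)$ for every $n\ge2$.

\section{Extending the row inequality}\label{extension}

For $Q=0$ the next lemma is a variant of Balla's argument. The matrix $Q$ allows
us to use paths of length two as well.

\begin{lemma}\label{row}
Let $(A,h)$ be a system, let $Q$ be hollow with $0\le Q\le A^2$, and put
$f=h+Ah+Qh$. Then the numbers $\Delta_i=1+f_i^2-|A_i|^2$ satisfy
\[
\Delta_i\ge|Q_i|^2\qquad\text{and}\qquad\sum_i\Delta_i\le|f|^2+w^2-2k .
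\]
\end{lemma}

\begin{proof}
Let $x=e_i+A_i+Q_i$. Then $|x|^2=1+|A_i+Q_i|^2$ and $\langle h,x\rangle=f_i$.
Dropping non-negative terms, we get
\[
x^\top Ax\ge2\langle A_i,A_i+Q_i\rangle+2\langle Q_i,(A^2)_i\rangle
\ge2|A_i|^2+2\langle A_i,Q_i\rangle+2|Q_i|^2 .
\]
Hence $0\le x^\top Gx\le\Delta_i-|Q_i|^2$. The matrix $G-2I$ has the eigenvalue
$-2$ with multiplicity $(N+k)/2$. Therefore
\[
2(N+k)\le\|hh^\top-I-A\|_F^2\le w^2+N+\|A\|_F^2 ,
\]
and this is the second claim.
\end{proof}

Call $i$ and $j$ \emph{partners} if $A_{ij}\ge0.9$. If $\delta\le\frac1{20}$,
then an index has at most one partner, by Lemma~\ref{norm} and
$0.9\sqrt2>1+3\delta$. The same lemma gives $A_{ij}\le1+2\delta$. Put
\[
m_i=\max_jA_{ij},\qquad\tau_i=(1-m_i)_+ .
\]

\begin{lemma}\label{most}
If $k\ge0$ and $\delta\lambda^3\le10^{-4}$, then $\sum_i\tau_i\le700\lambda^3$.
\end{lemma}

\begin{proof}
Let $P$ be the set of indices which have a partner, and let $Z$ be its
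complement. Take any $Z_0\subseteq Z$ with $|Z_0|\delta\le1$. Let $A'$ arise from
$A$ by keeping only the entries between partners, and let $Q$ be the
off-diagonal part of $A_{*Z_0}A_{*Z_0}^\top+A'A$. Since $Z_0$ and $P$ are
disjoint, $Q\le A^2$. By Lemma~\ref{norm}, $\|Q\|\le9\lambda+2\lambda$, so
$|f|\le13\lambda^{3/2}$. With $r_v=|A_v|^2$, Lemma~\ref{row} gives
\[
\sum_v(1-r_v)_+\le170\lambda^3\qquad\text{and}\qquad\|Q\|_F^2\le170\lambda^3 .
\]
Each $Q_{il}$ is a sum of terms $A_{iv}A_{vl}$, and $Q_{il}^2$ is at least the sum
of their squares. Sorting these by $v$ yields
$\|Q\|_F^2\ge\sum_{v\in P\cup Z_0}q_v$, where
\[
q_v=r_v(r_v-m_v^2)\ \text{ for }v\in Z_0,\qquad
q_v=m_v^2(r_v-m_v^2)\ \text{ for }v\in P .
\]
For $v\in P\cup Z_0$ we have $\tau_v\le(1-m_v^2)_+\le2(1-r_v)_++2q_v$. This is
clear if $r_v<\frac12$, and otherwise it follows from $r_v-m_v^2\le2q_v$. Thus
$\sum_{v\in P\cup Z_0}\tau_v\le680\lambda^3$.

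As $\tau_v>0.1$ on $Z$, we get $|Z_0|\le6800\lambda^3$. If $|Z|\delta>1$, we could
choose $|Z_0|=\lfloor1/\delta\rfloor>6800\lambda^3$. So we may take $Z_0=Z$.
\end{proof}

We remove the remaining indices by an orthogonal projection.

\begin{lemma}\label{contract}
Let $(A,h)$ be a system, and let $S$ and $P$ be disjoint sets of indices with
$\|A_S\|<1$. Put $M=(I-A_S)^{-1}\ge0$ and
\[
h'=\frac{h_P+A_{PS}Mh_S}{\sqrt{1+h_S^\top Mh_S}},\qquad
G'=I-A_P-A_{PS}MA_{SP}+h'h'^\top .
\]
Then $G'$ is positive semidefinite, and $\rk G'\le\rk G-|S|$.
\end{lemma}

\begin{proof}
In the matrix
$\left(\begin{smallmatrix}I-A&h\\h^\top&-1\end{smallmatrix}\right)$, restricted
to $S$, $P$ and the last index, eliminate the block $S$ and the last index. If
$S$ goes first, the result is $G'$. If the last index goes first, the result is
the Schur complement of the positive definite block $G_S$ in $G_{S\cup P}$.
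\end{proof}

In particular let $S=\{p\}$ and $\pi=A_p$, and suppose that all $\pi_i<1$. After
a diagonal scaling we obtain a system on the other indices,
\begin{equation}\label{atp}
A'_{ij}=\frac{A_{ij}+\pi_i\pi_j}{\sqrt{(1-\pi_i^2)(1-\pi_j^2)}}\quad(i\ne j),
\qquad
h'_i=\frac{h_i+\pi_ih_p}{\sqrt{(1+h_p^2)(1-\pi_i^2)}} .
\end{equation}
We call it the \emph{contraction at $p$}. Its excess is at least $k+1$.

The next lemma deals with the pairs. The use of the kernel, and the quadratic
majorant for the absolute value, come from the treatment of antipodal codes by
Bukh and Cox~\cite{BC}. We exploit the fact that the majorant is positive
semidefinite, and we add weights $b_i$.

\begin{lemma}\label{pairs}
Let $L$ be a symmetric matrix with indices $u_1,\dots,u_m,v_1,\dots,v_m$, whose
diagonal entries are at most $1$ and whose other entries are at most $0$. Suppose
that $L_{u_iv_i}\le-1+\tau_i$ with $\tau_i\ge0$, and that $G=L+hh^\top$ is
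positive semidefinite of rank at most $m-j$, where $j\ge1$. Then for all
$b_1,\dots,b_m>0$,
\[
j\Big(4-\max_i\frac{\tau_i(1+b_i)^2}{b_i}\Big)\le
\sum_i\Big(jb_i+\frac1{b_i}\Big)\big(h_{u_i}^2+h_{v_i}^2\big).
\]
\end{lemma}

\begin{proof}
The vectors $a\in\R^m$ with $(a,-a)\in\ker G$ form a space of dimension at least
$j$. Let $\Pi$ be the orthogonal projection onto a $j$-dimensional subspace of
it. Put $q_i=\sqrt{b_i\Pi_{ii}}$ and
\[
F_{il}=\frac12\Big(q_iq_l+\frac{\Pi_{il}^2}{q_iq_l}\Big),
\]
with $F_{il}=0$ if $q_iq_l=0$. Then $F_{il}\ge|\Pi_{il}|$, and $F\succeq0$ by the
Schur product theorem. Hence
\[
Y=\begin{pmatrix}F&F\\F&F\end{pmatrix}-
\begin{pmatrix}\Pi&-\Pi\\-\Pi&\Pi\end{pmatrix}
\]
is non-negative. The columns of the second term lie in $\ker G$, so
\[
0\le\tr(GY)=\tr(LY)+h^\top Yh .
\]
In $\tr(LY)$ we keep only the diagonal and the pairs:
\begin{align*}
\tr(LY)&\le\sum_i\big(2(F_{ii}-\Pi_{ii})-2(1-\tau_i)(F_{ii}+\Pi_{ii})\big)\\
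&=-\sum_i\Pi_{ii}\Big(4-\frac{\tau_i(1+b_i)^2}{b_i}\Big).
\end{align*}
Let $g_i=h_{u_i}+h_{v_i}$. By the Cauchy--Schwarz inequality, $\tr\Pi=j$ and
$\sum_l\Pi_{il}^2=\Pi_{ii}$, we have
\[
h^\top Yh\le g^\top Fg\le\frac j2\sum_ib_ig_i^2+\frac12\sum_i\frac{g_i^2}{b_i}.
\]
The lemma follows, since $g_i^2\le2(h_{u_i}^2+h_{v_i}^2)$.
\end{proof}

\begin{theorem}\label{weight}
For every $\gamma>0$ there is a $c>0$ such that every system with $k\ge1$ and
$\delta\lambda^3\le c$ satisfies $w\ge(2-\gamma)\sqrt{\lceil k/2\rceil}$.
\end{theorem}

\begin{proof}
It is enough to prove this with $2-7\gamma$ in place of $2-\gamma$, for
$\gamma\le\frac14$. Let $P=\{i:\tau_i\le\gamma^2\}$, and let $Z$ be its
complement. The set $P$ consists of $m$ pairs of partners, and partners have the
same value of $\tau$. Put $\eta=700c/\gamma^2$ and choose $c$ so small that
$\eta\le\frac13$. By Lemma~\ref{most},
\[
\delta\Big(|Z|+\sum_{i\in P}\tau_i\Big)\le\eta .
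\]
Lemmas~\ref{norm} and~\ref{half} give $S\subseteq Z$ with $|S|\ge|Z|/2$ and
$\|A_S\|\le\frac23$. Apply Lemma~\ref{contract} to $S$ and $P$. The matrix $G'$
has rank at most $(N-k)/2-|Z|/2=m-k/2$, so it satisfies the hypotheses of
Lemma~\ref{pairs} with $j=\lceil k/2\rceil$.

We have $0\le h'\le h_P+A_{PS}y$, where $y=Mh_S$ and $|y|\le3\sqrt\eta$. By
Lemma~\ref{norm} and \eqref{wone},
\[
|h'|\le\sqrt w+9\sqrt{\lambda\eta}\le(1+13\sqrt\eta)\sqrt w .
\]
Let $T_{ii}$ be $1$ on $S$, $\sqrt{\tau_i}$ on $P$, and $0$ elsewhere. Then
$|Th|^2\le\eta$ and $\|T_PA_{PS}\|\le\|TAT\|\le2$. Hence
\[
\sum_{i\in P}\tau_ih_i'^2\le(\sqrt\eta+6\sqrt\eta)^2=49\eta .
\]
For each pair choose $b_i=j^{-1/2}+\tau_i/\gamma$. Then $b_i\le2$ and
$\tau_i/b_i\le\gamma$, and Lemma~\ref{pairs} gives
\[
j(4-9\gamma)\le2\sqrt j\,(1+13\sqrt\eta)^2w+49j\eta/\gamma .
\]
For small $c$ this implies $j(4-10\gamma)\le2\sqrt j\,(1+\gamma)w$, and so
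$w\ge(2-7\gamma)\sqrt j$.
\end{proof}

One more contraction turns this bound into a precise description of the systems
of excess two.

\begin{corollary}\label{matching}
There are constants $K,\delta_0>0$ with the following property. In every system
with $k\ge2$, $w\le2.1$ and $\delta\le\delta_0$, the indices split into pairs such
that $|A_{ij}-1|\le K\delta$ if $\{i,j\}$ is a pair, and $A_{ij}\le K\delta$
otherwise.
\end{corollary}

\begin{proof}
Since $2\sqrt2>2.5$, Theorem~\ref{weight} gives $c_0>0$ such that no system has
excess at least $3$, weight at most $2.5$ and mesh at most $c_0$. Let $K_0$ be a
large constant, and suppose that all entries of some row $\pi=A_p$ are at most
$1-K_0\delta$. The contraction at $p$ has excess at least $3$. From
$1-\pi_i^2\ge K_0\delta$ we get
\[
h_i'^2\le\frac4{K_0}\qquad\text{and}\qquad
h_i'^2\le(h_i+\pi_ih_p)^2+\frac{4\pi_i^2}{K_0}.
\]
As $|\pi|\le\|A\|\le4$, its weight is at most $(\sqrt w+4\sqrt\delta)^2+64/K_0$.
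For large $K_0$ and small $\delta_0$ this is a contradiction.

So every index $i$ has a partner $j$ with $1-K_0\delta\le A_{ij}\le1+2\delta$.
Testing $G$ against the indicator vector of two pairs shows that the four entries
between these pairs have sum at most $(2K_0+8)\delta$.
\end{proof}

\section{The main result}\label{result}

In this section and the next, $n$ tends to infinity and all implied constants are
absolute. We first record two routine estimates.

\begin{lemma}\label{small}
Let $m\in\{n,n+1\}$, and let $X\in\R^{m\times m}$ be non-negative and hollow with
entries $O(1/n)$.
\begin{enumerate}
\item[(i)] Let $a\ge0$ and $|a|^2=m$. Put $\sigma=\sum a_i$ and $W=m-\sigma^2/m$.
If $W=O(1)$, then $a_i=O(1)$ and $\|X\|_1=O(a^\top Xa+W)$.
\item[(ii)] If $\|X\|_1=O(\sqrt n)$, then $\|X\|=o(1)$, and
$\tilde X=\sum_{t\ge1}X^t$ has entries $O(1/n)$. Moreover
$\|\tilde X\|_1=O(\|X\|_1)$ and $\tr\tilde X=O(\|X\|_1/n)$.
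\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $W=\sum(a_i-\sigma/m)^2$ and $\sigma/m\to1$. So $a_i=O(1)$, and only
$O(W)$ of the $a_i$ are below $\frac12$. Each of the corresponding rows and
columns has sum $O(1)$, and the other entries have sum at most $4a^\top Xa$.

(ii) We have $\|X\|^2\le\|X\|_F^2=O(\|X\|_1/n)$. Rows and columns have squared
length $O(1/n)$, and $|X\one|^2$ and $|X^\top\one|^2$ are $O(\|X\|_1)$. For $t\ge2$
write $X^t=XX^{t-2}X$. Its entries, their sum and its trace are at most
$\|X\|^{t-2}$ times $O(1/n)$, $O(\|X\|_1)$ and $\|X\|_F^2$, respectively. Now sum
over $t$.
\end{proof}

Next we describe the optimal code. For $0<\eps\le1/n$ put
\[
\theta=\frac{\eps}{1+n\eps},\qquad d=\frac{1+\theta}{1-\theta},\qquad
\Phi(\eps)=d-n\eps-\eps\sqrt{\frac{n(1+n\eps)}{1+\eps}} .
\]
In terms of $s=1+1/\eps=1/z$ we have
\[
(s-1)\Phi(\eps)=\frac{(s-n)(s+n-1)}{s+n-2}-\sqrt{\frac{n(s+n-1)}s}.
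\]
So $\Phi(\eps)$ has the same sign as
\[
s(s+n-1)(s-n)^2-n(s+n-2)^2=(s-1)\big((s+n)(s-n)^2-4n(n-1)\big).
\]
By \eqref{cubic}, $s_n\ge n+1$ and $s_n=n+\sqrt{2n}+O(1)$. With
$\eps_n=1/(s_n-1)$ we conclude that $\Phi(\eps_n)=0$, and that $\Phi(\eps)>0$ for
$0<\eps<\eps_n$.

\begin{lemma}\label{code}
For every $n\ge2$ there is a code $\mathcal C_n$ of $2n+1$ points in $\R^n$ with
$z=1/s_n$.
\end{lemma}

\begin{proof}
Let $\eps=\eps_n$, and let $v_1,\dots,v_n$ be a basis of $\R^n$ with Gram matrix
$I+\eps J$. Define $u_i$ by $\langle u_i,v_i\rangle=\eps-d$ and
$\langle u_i,v_l\rangle=\eps$ for $l\ne i$. Since $(I+\eps J)^{-1}=I-\theta J$, the
$u_i$ have Gram matrix $d^2I+(\eps-\theta(1+d)^2)J$. Its diagonal entries are
$1+\eps$, because $d^2-\theta(1+d)^2=1$. Let $p$ be the negative multiple of
$\sum v_i$ with $|p|^2=1+\eps$. Then $\langle p,v_i\rangle<0$ and
\[
\langle p,u_i\rangle=(d-n\eps)\sqrt{\frac{1+\eps}{n(1+n\eps)}}=\eps .
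\]
It remains to scale all vectors to length one.
\end{proof}

Thus $\mathcal C_n$ consists of a pole and two regular simplices in parallel
hyperplanes. We make no claim of novelty for it. It is the pentagon for $n=2$,
and the optimal code of Sch\"utte and van der Waerden~\cite{SW} for $n=3$. For
$n=4$ and $n=5$ it has the angles $80.67\ldots^\circ$ and $82.36\ldots^\circ$ of the
best codes quoted in~\cite{P}.

\begin{theorem}\label{main}
For all sufficiently large $n$ we have $\rho(n,2n+1)=1/s_n$, and $\mathcal C_n$ is
the only optimal code up to isometry.
\end{theorem}

\begin{proof}
Take a code with $2n+1$ points and $0<\eps\le\eps_n$. We identify the indices with
the scaled vectors, which have squared length $1+\eps$.

\smallskip\noindent\emph{Step 1: the pairs.}
The number of indices is odd, so some index $p$ has no partner. Let $\pi=A_p$. Then
$\pi_i<0.9$, and $|\pi|\le4$ gives $\sum\pi_i=O(\sqrt n)$. The contraction
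$(A',h')$ at $p$ has excess at least $2$, and
\[
h_i'^2\le\eps\,\frac{1+\pi_i}{1-\pi_i}\le\eps(1+20\pi_i).
\]
Its mesh is $O(1/n)$ and its weight is $w'\le2+o(1)$. So Corollary~\ref{matching}
splits its indices into pairs $u_i,v_i$, where $1\le i\le n$. Lemma~\ref{pairs} with
$j=1$ and $b_i=1$ gives
\[
2-O(1/n)\le w'\le\eps\Big(2n+20\sum_i\pi_i\Big).
\]
Since $1/\eps\ge n+\sqrt{2n}-O(1)$, it follows that $n\eps\to1$ and
$\sum\pi_i\ge\sqrt n/10$. Hence for every index $i\ne p$ there is an index $l$
outside the pair of $i$ with $\pi_l\ge1/(30\sqrt n)$. By \eqref{atp},
$\pi_i\pi_l\le A'_{il}=O(1/n)$, so $\pi_i=O(n^{-1/2})$. Thus corresponding entries
of $A$ and $A'$ differ by $O(1/n)$.

We have shown that $d_i=A_{u_iv_i}=1+O(1/n)$, and that all other entries of $A$
outside the row and column of $p$ are $O(1/n)$.

\smallskip\noindent\emph{Step 2: a linear dependence.}
The $n+1$ vectors $p$ and $u_i-v_i$ are dependent, say
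\[
\sum_ia_i(u_i-v_i)=bp,\qquad|a|^2=n,\qquad b\ge0 .
\]
Exchanging $u_i$ and $v_i$ where necessary, we may assume that $a\ge0$. Let
$U=\{u_i\}$ and $V=\{v_i\}$, and write
\[
A_{UV}=R=D+E,\qquad A_V=C,
\]
where $D=\operatorname{diag}(d_i)$ and $E$ is hollow. Let $\sigma=\sum a_i$ and
$W=n-\sigma^2/n$.

The vectors $\uu=\sum a_iu_i$ and $\vv=\sum a_iv_i$ have the same component
orthogonal to $p$. Put $x=\langle\uu,p\rangle/|p|$ and
$y=-\langle\vv,p\rangle/|p|$. Then
\[
-\langle\uu,\vv\rangle\le xy,\qquad x+y\ge0,\qquad
x\le\frac{\eps\sigma}{\sqrt{1+\eps}},\qquad y\le|\vv| .
\]
If $x<0$, then $y>0$. So for either sign of $x$ we have
$xy\le\eps\sigma|\vv|/\sqrt{1+\eps}$. Written out, this gives
\[
\sum_id_ia_i^2+a^\top Ea\le\eps\sigma^2+
\frac{\eps\sigma}{\sqrt{1+\eps}}\sqrt{n+\eps\sigma^2-a^\top Ca}.
\]
We use $\sigma^2=n^2-nW$ in the first term on the right, and $\sigma\le n$ in the
second. By concavity of the square root and $n+\eps n^2\le2n$, the right side is at
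most
\[
n\big(d-\Phi(\eps)\big)-n\eps W-
\frac{n\eps}{\sqrt{1+\eps}}\cdot\frac{a^\top Ca}{2\sqrt{2n}} .
\]
Put $\Lambda=W+a^\top Ea+a^\top Ca/\sqrt n$. As $n\eps\to1$, we obtain
\begin{equation}\label{key}
n\Phi(\eps)+\tfrac13\Lambda\le\sum_i(d-d_i)a_i^2 .
\end{equation}
The right side is $O(1)$ and $\Phi(\eps)\ge0$, so $\Lambda=O(1)$.
Lemma~\ref{small}(i) now gives
\[
a_i=O(1),\qquad\|E\|_1=O(\Lambda),\qquad\|C\|_1=O(\sqrt n\,\Lambda).
\]

\smallskip\noindent\emph{Step 3: the numbers $d_i$.}
By Lemma~\ref{small}(ii) we may apply Lemma~\ref{contract} with $S=V$, $P=U$ and
$M=I+\tilde C$. Since $|V|=n$, we get $G'=0$. The diagonal of this equation reads
\begin{equation}\label{diag}
R_i^\top MR_i=1+\frac{\eps\,(1+R_i^\top M\one)^2}{1+n\eps+\eps\|\tilde C\|_1}.
\end{equation}
As $R_i^\top M\one\ge d_i$, the right side is at least
$1+\theta(1+d_i)^2-O(\|C\|_1/n^2)$. The entries of $E$ and $\tilde C$ are $O(1/n)$,
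so the left side is
\[
d_i^2+d_i^2\tilde C_{ii}+|E_i|^2+2d_i(\tilde CE_i)_i+E_i^\top\tilde CE_i
=d_i^2+O\Big(\tilde C_{ii}+\frac1n\sum_lE_{il}\Big).
\]
Note that $1+\theta(1+d_i)^2-d_i^2=(1-\theta)(1+d_i)(d-d_i)$. Summing over $i$ and
using Lemma~\ref{small}(ii), we find
\[
\sum_i(d-d_i)_+=O\Big(\frac{\|C\|_1+\|E\|_1}n\Big)=O\Big(\frac\Lambda{\sqrt n}\Big).
\]

\smallskip\noindent\emph{Step 4: conclusion.}
Now \eqref{key} becomes $n\Phi(\eps)+\frac13\Lambda\le O(\Lambda/\sqrt n)$. For large
$n$ this forces $\Lambda=0$ and $\Phi(\eps)=0$. Hence $\eps=\eps_n$, $a=\one$ and
$C=E=0$, and \eqref{diag} gives $d_i=d$. This determines the $v_i$ up to isometry,
and then the $u_i$. Finally $\langle\uu,\vv\rangle=n(n\eps-d)<0$, so $\uu\ne\vv$, and
$p$ is the positive multiple of $\uu-\vv$ with the right length. So there is only one
code with $\eps\le\eps_n$, and by Lemma~\ref{code} it is $\mathcal C_n$.
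\end{proof}

\section{The Petersen code revisited: $2n+2$ points}\label{petersen}

Bachoc and Vallentin~\cite{BV} proved by semidefinite programming that
$\rho(4,10)=\frac16$. The optimal code comes from the Petersen graph, that is, from
a pentagon and its complement joined by a matching. The same construction works for
every \emph{conference graph}, a strongly regular graph with parameters
$(n+1,\frac n2,\frac n4-1,\frac n4)$. The Paley graphs are examples, for every prime
power $n+1\equiv1\pmod4$.

\begin{theorem}\label{two}
For all sufficiently large $n$ we have $\rho(n,2n+2)\ge1/(n+2)$. Equality holds if
there is a conference graph on $n+1$ vertices.
\end{theorem}

\begin{proof}
Let $m=n+1$, so that $z=1/(n+2)$ corresponds to $\eps=1/m$. Take a code with $2m$
points and $0<\eps\le1/m$. Corollary~\ref{matching} gives pairs $u_i,v_i$. The $m$
vectors $u_i-v_i$ are dependent. After exchanges within pairs there is $a\ge0$ with
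$|a|^2=m$ and $\sum a_iu_i=\sum a_iv_i=:y$. Write
\[
I-A=\begin{pmatrix}I-B&-R\\-R^\top&I-C\end{pmatrix},\qquad R=D+E,
\]
where $D=\operatorname{diag}(d_i)$ with $d_i=1+O(1/n)$, and $B,C,E$ are hollow with
entries $O(1/n)$. Let $W$ be as in Lemma~\ref{small}. Expanding
$|y|^2=\langle\sum a_iu_i,\sum a_iv_i\rangle$ gives
\begin{equation}\label{keytwo}
|y|^2+a^\top Ea+m\eps W+m(1-m\eps)=\sum_i(1-d_i)a_i^2 .
\end{equation}
The right side is $O(1)$. Hence $m\eps\to1$ and $\Lambda=W+a^\top Ea=O(1)$. By
Lemma~\ref{small}(i), $a_i=O(1)$ and $\|E\|_1=O(\Lambda)$.

Apply Lemma~\ref{small}(ii) to $D^{-1}E$. It shows that $R$ is invertible, and that
\[
Y=R^{-1}-D^{-1}=\sum_{t\ge1}(-D^{-1}E)^tD^{-1}
\]
satisfies $\|Y\|_1=O(\Lambda)$ and $\sum|Y_{ii}|=O(\Lambda/n)$. The matrix
$I-A=G-\eps J$ has rank at most $m$. Therefore $R^\top=(I-C)R^{-1}(I-B)$, and on the
diagonal
\[
d_i=\frac1{d_i}+(CD^{-1}B)_{ii}+\big((I-C)Y(I-B)\big)_{ii}.
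\]
The middle term is non-negative, and $B+C+BC$ has entries $O(1/n)$. So
\[
\sum_i(1-d_i)_+\le\sum_i\Big(\frac1{d_i}-d_i\Big)_+
\le\sum_{i,l}|Y_{il}|\big((I+B)(I+C)\big)_{li}=O(\Lambda/n).
\]
Now \eqref{keytwo} gives $\frac12\Lambda+m(1-m\eps)\le O(\Lambda/n)$, and thus
$\eps=1/m$ for large $n$.

For the construction, let $H$ and $\bar H$ be the adjacency matrices of a conference
graph and of its complement. Then $H\bar H=\frac n4(J-I)$, so $X=I-\frac4nH$ has the
inverse $I-\frac4n\bar H$. Further $X\one=-\one$, and on $\one^\perp$ the eigenvalues
of $X$ are $(\sqrt m\pm1)^2/n>0$. The matrix
\[
G=\begin{pmatrix}X&-I\\-I&X^{-1}\end{pmatrix}+\frac1mJ
\]
annihilates $(\one,0)$ and $(0,\one)$. On $\one^\perp\oplus\one^\perp$ it is positive
semidefinite of rank $n$. So it is the Gram matrix of a code with $\eps=1/m$.
\end{proof}

It is natural to expect that Theorems~\ref{main} and~\ref{two} hold for every
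$n\ge2$. We have not been able to prove this, and in particular we do not settle the
cases $(4,9)$ and $(5,11)$ from~\cite{P}. A proof cannot rely on partners alone. The
second subconstituent of the Hoffman--Singleton graph has the spectrum
$6^1\,2^{21}(-1)^6(-3)^{14}$, see~\cite{BCN}. If $A$ is half its adjacency matrix, then
$I-A+\frac1{21}J$ gives $42$ points in $\R^{20}$ with $z=\frac1{22}$, and no index has
a partner.

\section{Balla revisited: $2n+k$ points}\label{range}

Theorem~\ref{weight} shows that the conjectured order $k^{1/3}$ is wrong when $n$ is
large compared with $k$. It becomes correct at $k=n^{3/4}$, after a range in which the
order does not depend on $k$.

\begin{theorem}\label{order}
\begin{enumerate}
\item[(i)] Uniformly for $n\ge2$ and $1\le k\le n$,
\[
n\,\rho(n,2n+k)=
\begin{cases}
\Theta(k^{1/2}),&\text{if }k\le n^{1/2},\\
\Theta(n^{1/4}),&\text{if }n^{1/2}\le k\le n^{3/4},\\
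\Theta(k^{1/3}),&\text{if }k\ge n^{3/4}.
\end{cases}
\]
\item[(ii)] If $k=o(\sqrt n)$, then
$n\,\rho(n,2n+k)\ge(1-o(1))\sqrt{\lceil k/2\rceil}$. If also $k\to\infty$, then
$n\,\rho(n,2n+k)=(1+o(1))\sqrt{k/2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The upper bounds are proved in the appendix. For the lower bounds take the system of
an optimal code. It has $\delta=\eps=w/N$, and $z=\eps/(1+\eps)$.

Let $c$ be the constant of Theorem~\ref{weight} for $\gamma=1$. If
$\delta\lambda^3\le c$, then $w\ge\sqrt{k/2}$. Otherwise $(1+w)^4>cN$, and with
\eqref{wone} we get $w=\Omega(n^{1/4})$. As $N\le3n$, we obtain
$nz=\Omega(\min\{k^{1/2},n^{1/4}\})$. Together with \eqref{balla} this gives the lower
bounds in (i).

For (ii), fix $\gamma>0$ and suppose that $w<(2-\gamma)\sqrt{\lceil k/2\rceil}$. Then
$\delta\lambda^3=O(k^2/n)=o(1)$, contrary to Theorem~\ref{weight}. Since
$N=(2+o(1))n$, the lower bound follows.
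\end{proof}

\appendix
\section{Codes used for the upper bounds in Theorem~\ref{order}}

We may assume that $n$ is large. One can always delete points, or add a new dimension
together with its two unit vectors. Hence
\begin{equation}\label{mono}
\rho(n,2n+k)\le\rho(n',2n'+k')\qquad\text{for }n'\le n\text{ and }k'\ge k\ge1 .
\end{equation}

\subsection*{The range $k\le n^{1/2}$}
This is the construction of Bukh and Cox~\cite{BC}. We repeat it because we need
estimates which are uniform in $k$.

Take $\kappa\ge2$ orthonormal bases of $\R^j$ which are \emph{mutually unbiased}, so
that vectors from different bases have scalar product $\pm j^{-1/2}$. Let $\Gamma$ be
the Gram matrix of all $\kappa j$ vectors. It has the eigenvalue $\kappa$ with
multiplicity $j$, and its other eigenvalues are $0$. With $J_t$ the all-ones matrix of
order $t$, the matrix
\[
I-\frac{(\Gamma-I)\otimes J_t}{(\kappa-1)t}
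\]
is therefore the Gram matrix of $\kappa jt$ unit vectors in dimension $\kappa jt-j$.
Add their negatives and let $t=\lfloor n/(\kappa j)\rfloor$. For $2j\ge k$ and $t\ge1$,
\eqref{mono} gives
\begin{equation}\label{mub}
\rho(n,2n+k)\le\frac1{(\kappa-1)\sqrt j\,\lfloor n/(\kappa j)\rfloor}.
\end{equation}
For part (i) let $j$ be the least power of two with $2j\ge k$. The standard basis and a
Hadamard basis give $\kappa=2$, and $\rho(n,2n+k)\le4\sqrt k/n$.

For part (ii) fix $\kappa$. By the prime number theorem for arithmetic progressions,
there is a prime $r-1\equiv3\pmod4$ such that $j=r^2$ satisfies
$k\le2j\le(1+o(1))k$. A Hadamard matrix of order $r$ exists by Paley's
construction~\cite{Pa}. For large $r$ there are $\kappa-2$ mutually orthogonal Latin
squares of order $r$ \cite{CES}. They give $\kappa$ partitions of $r^2$ coordinates into
blocks of size $r$, such that blocks from different partitions share exactly one
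coordinate. Following Wocjan and Beth~\cite{WB}, place a Hadamard basis on each block.
This yields $\kappa$ mutually unbiased bases of $\R^j$. By \eqref{mub},
\[
n\,\rho(n,2n+k)\le(1+o(1))\frac\kappa{\kappa-1}\sqrt{k/2},
\]
and $\kappa$ is arbitrary.

\subsection*{The range $k\ge n^{1/2}$}
Let $k^*=\max\{k,n^{3/4}\}$. We show that $\rho(n,2n+k)=O((k^*)^{1/3}/n)$. We start
from the character sums behind the two-weight codes of elliptic quadrics,
see~\cite{CK}.

Let $q\ge4$ be a power of two, and let $\psi:\F_q\to\{\pm1\}$ be a non-trivial additive
character. Let $H$ be an additive subgroup of $\F_q$ of order $r\ge4$. The group
$\F_q\times H\times\F_{q^2}$ has order $m=q^3r$. Let $\mathcal A$ be the set of its
characters
\[
\chi_{x,y}(a,b,c)=\psi\big(ax+by^{q+1}/x+cy+(cy)^q\big),
\qquad x\in\F_q\setminus\{0\},\quad y\in\F_{q^2}.
\]
These $\ell=q^2(q-1)$ characters have distinct restrictions to the subgroup $b=0$.

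We claim that $\varphi(g)=\sum_{\chi\in\mathcal A}\chi(g)$ is at most $q$ for all
$g=(a,b,c)\ne0$. If $b=0$, then $\varphi(g)$ is $0$ or $-q^2$. If $b\ne0$, replace $y$ by
$y+c^qx/b$. The argument of $\psi$ becomes $x(a+c^{q+1}/b)+by^{q+1}/x$. The map
$y\mapsto y^{q+1}$ takes each non-zero value in $\F_q$ exactly $q+1$ times, so
$\sum_y\psi(by^{q+1}/x)=-q$. Thus
\[
\varphi(g)=-q\sum_{x\ne0}\psi\big(x(a+c^{q+1}/b)\big)\le q .
\]

Let $\chi_0$ be a non-trivial character which depends only on $b$. Then
$\mathcal B=\mathcal A\cup\chi_0\mathcal A$ has $2\ell$ elements. For every group element
$g$ and both signs define
\[
x_{g,\pm}=\big(\sqrt2\,\chi(g)\big)_{\chi\in\mathcal A}\oplus
\big(\pm\chi(g)\big)_{\chi\notin\mathcal B}\ \in\ \R^{m-\ell}.
\]
These vectors have squared length $m$, and
$\langle x_{g,+},x_{g,-}\rangle=4\ell-m\le0$. For $g\ne g'$, orthogonality of characters
shows that the scalar products are
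\[
\big(2\pm(1+\chi_0(g+g'))\big)\varphi(g+g')\le4q .
\]
Hence $\rho(m-\ell,2m)\le4q/m$.

Now let $q$ be the least power of two with $q^3\ge k^*$. Then $2\ell\ge k$, $q^4\ge n$
and $q\le2(k^*)^{1/3}$. If $4q^3\le n$, let $r$ be the largest power of two with
$q^3r\le n$. Then $4\le r\le q$ and $n/2<m\le n$, so \eqref{mono} gives
$\rho(n,2n+k)\le8q/n$.

If $4q^3>n$, then $k^*>n/32$, and it suffices to show that $\rho(n,3n)=O(n^{-2/3})$.
This case was already noted in~\cite{B}. Take instead the largest power of two $q$ with
$q^3\le n$, and let $r=q$. The $q^4\ge3n$ vectors $(\chi(g))_{\chi\in\mathcal A}$ lie in
dimension $\ell\le n$, and after scaling they form a code with
$z\le q/\ell=O(n^{-2/3})$.

\end{document}
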